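\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}
\title{Projections and quasi-isometric rigidity for $\mathrm{Aut}(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS subject classification: 20F65, 20F28, 20E08.}

\begin{abstract}
We show that for $n\geq3$ every quasi-isometry of the automorphism group
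$\Aut(F_n)$ of a free group is at bounded distance from a left
translation. Hence a finitely generated group quasi-isometric to
$\Aut(F_n)$ maps with finite kernel onto a subgroup of finite index.
The proof restricts based sphere systems to lines. The resulting
Lipschitz retractions control quasi-flats of top dimension, and we use
them to show that quasi-isometries preserve the fibres of
$\Aut(F_n)\to\Out(F_n)$.
\end{abstract}
\maketitle

\section{Introduction}

The extended \emph{mapping class group} of a surface of finite type is
determined by its large-scale geometry. Apart from a few small surfaces,
each of its quasi-isometries is at bounded distance from a left
translation \cite{BKMM12,H05}. The first case of this theorem, due to
Mosher and Whyte \cite{Mo09}, was that of a surface with one puncture.
Forgetting the puncture makes the mapping class group a coarse bundle
whose fibres are planes. Cycles of top dimension are unions of fibres,
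and this forces quasi-isometries to preserve the bundle.

For a free group $F_n$, forgetting a basepoint corresponds to the sequence
\[1\to F_n\to\Aut(F_n)\to\Out(F_n)\to1.\]
The analogy with surfaces (see \cite{BV06}) has led to several rigidity
theorems. For $n\geq3$ the group $\Out(F_n)$ is its own abstract
commensurator \cite{FH07,HW20}, and it is rigid for measure equivalence
\cite{GH21}. Bridson and Wade \cite{BW24} showed that $\Aut(F_n)$ is its
own abstract commensurator as well. To our knowledge, quasi-isometric
rigidity has been open for both groups in every rank $n\geq3$. We settle
it for $\Aut(F_n)$.

\begin{introthm}\label{main}
Let $n\geq3$. For every $L\geq1$ there is a number $D>0$ such that every
$(L,L)$--quasi-isometry of $\Aut(F_n)$ is within distance $D$ of a unique
left translation.
\end{introthm}

\begin{introcor}\label{groups}
Let $n\geq3$. A finitely generated group which is quasi-isometric to
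$\Aut(F_n)$ admits a homomorphism to $\Aut(F_n)$ with finite kernel and
with image of finite index.
\end{introcor}

Commensurations are quasi-isometries, so Theorem~\ref{main} strengthens
the result of Bridson and Wade. It is false for $n=2$, since $\Aut(F_2)$
is a proper subgroup of finite index in the extended mapping class group
of the five-punctured sphere (compare \cite{BW24}). Our argument needs the
basepoint, and it does not decide the question for $\Out(F_n)$.

\medskip
The fibres of $\Aut(F_n)\to\Out(F_n)$ are trees. A cycle of top dimension
meets a fibre only in a union of lines, and these lines may change from
fibre to fibre. Thus neither the argument of Mosher and Whyte nor the
theory of bundles with Poincar\'e duality fibres \cite{Ma21} applies.

To control these lines we use projections resembling those of Hamenst\"adt and
Hensel \cite{HH11}. They obtain Lipschitz retractions, including those of
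Handel and Mosher \cite{HM13}, by restricting sphere systems to a fixed
submanifold in minimal position. Once the restriction has been made
canonical, for instance by a basepoint, the Lipschitz property can be
checked by adding one sphere at a time. We restrict based sphere systems
to a line in the universal cover. The resulting retractions show that a
quasi-flat of top dimension involves only boundedly many lines.

We apply this to the image of a flat generated by Nielsen automorphisms.
Such a flat branches along many families of walls. After passing to a
limit, each family which is crossed by the lines produces a non-cyclic
fixed subgroup of an automorphism, and there is room for at most $2n-2$
of these. The count singles out the direction of the inner automorphisms
and yields the following.

\begin{introthm}\label{fibres}
Let $n\geq3$. An $(L,L)$--quasi-isometric embedding of $\Aut(F_n)$ into
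itself maps each coset of $\Inn(F_n)$ into the $D$--neighbourhood of such
a coset, where $D$ depends only on $n$ and $L$.
\end{introthm}

\medskip
Section~\ref{sec:prelim} introduces the geometric model and its cycles.
The projections are constructed in Section~\ref{sec:proj}, and the bound
$2n-2$ is established in Section~\ref{sec:rigid}.
Section~\ref{sec:walls} is devoted to Theorem~\ref{fibres}. In
Section~\ref{sec:auto} we deduce Theorem~\ref{main} and
Corollary~\ref{groups}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq3$, $F=F_n$ and $d=2n-3$. We equip $\Gamma=\Aut(F)$ with
a left invariant word metric, and we fix a basis
$B=\{a,b_1,\dots,b_{n-1}\}$ of $F$. We often use the standard fact that
the $r$--neighbourhoods of finitely many subgroups of $\Gamma$ intersect
inside a finite neighbourhood of the intersection of these subgroups.

\medskip
A simple sphere system in the connected sum of $n$ copies of
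$S^1\times S^2$ lifts to the universal cover, where it has a dual tree.
This is a minimal free simplicial $F$--tree without vertices of valence
two. Deleting spheres corresponds to collapsing orbits of edges. The
realization $K$ of the poset of these trees is the spine of Outer space.
It is contractible of dimension $d$, and $\Out(F)$ acts on it properly
and cocompactly \cite{CV86,Ha95}. We write $T_c$ for the largest tree of
a simplex $c$. If $c$ has dimension $d$, then $T_c$ is trivalent.

To record a basepoint, form the disjoint union of the products
$c\times T_c$. For each face $c'$ of $c$, glue $c'\times T_c$ to
$c'\times T_{c'}$ by the collapse map. The result is a locally finite
cell complex $X$ of dimension $d+1$ with a projection $\pi:X\to K$. Its
cells are the products of a simplex $c$ with a vertex or an edge of
$T_c$. It is contractible, being a homotopy colimit of trees over a
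contractible poset.

The vertices of $X$ are the pairs $(T,v)$ with $v$ a vertex of $T$. An
edge of $X$ is either an edge of some $T$, or it joins a vertex to its
image under a collapse. All distances $d_X$ and $d_K$ are measured between
vertices in the one-skeleta. The group $\Gamma$ acts properly and
cocompactly on $X$. We identify $g\in\Gamma$ with the vertex $1$ of the
Cayley tree of the basis $g(B)$. This orbit map is a quasi-isometry, and
it takes the coset $g\,\Inn(F)$ onto the vertex set of that tree.

The boundary of each tree is identified with $\partial F$. A \emph{line}
$\ell$ is a pair of distinct points of $\partial F$. It has a copy in
every tree, and we denote by $X_\ell$ the set of vertices on these
copies. The following two facts will be used without mention.
\begin{enumerate}[i)]
\item The distance in $T$ between two of its vertices is bounded in terms
of their distance in $X$, uniformly in $T$. This holds by cocompactness.
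\item The copies of a line in $T$ and $T'$ have Hausdorff distance at most
$d_K(T,T')$, since a collapse maps one copy onto the other.
\end{enumerate}
Thus two rays in fibres of $\pi$ have finite Hausdorff distance if they
have the same endpoint. Otherwise each of them leaves every finite
neighbourhood of the other.

\medskip
A \emph{cycle} is a locally finite cellular cycle of top dimension in $K$
or $X$, with coefficients in $\Z/2$. The next lemma is a standard tool of
coarse topology (compare \cite{KK05,Mo09,BKS16}).

\begin{lemma}\label{lem:cycle}
Let $Z$ be $K$ or $X$, let $m=\dim Z$, and let $\varphi:\Z^m\to Z$ be a
coarse embedding. Exactly one nonzero cycle is supported in a finite
neighbourhood of the image of $\varphi$. The Hausdorff distance between
its support and this image is bounded in terms of the control functions
of $\varphi$.
\end{lemma}
\begin{proof}
Since $Z$ is uniformly contractible, $\varphi$ extends to a proper
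cellular map on $\R^m$ which sends cubes to uniformly bounded sets. Put
$z=\varphi_*[\R^m]$. On any finite neighbourhood $N$ of the image there
is a continuous coarse inverse $\rho:N\to\R^m$. The maps $\rho\varphi$
and $\varphi\rho$ are boundedly homotopic to the identity and to the
inclusion $N\to Z$, respectively.

The first homotopy gives $\rho_*z=[\R^m]$. So $\rho$ maps the support of
$z$ onto $\R^m$, which proves that $z\neq0$ and gives the distance bound.
By the second homotopy, any cycle in $N$ is homologous in $Z$ to $0$ or to
$z$. Homologous cycles are equal, as $Z$ has no cells of dimension $m+1$.
\end{proof}

Let $z$ be a cycle in $X$ and let $c$ be a $d$--simplex of $K$. The edges
$e$ with $c\times e$ in $z$ form a subgraph of $T_c$ with even valences.
Since $T_c$ is trivalent, this subgraph is a disjoint union of lines. We
call these lines the \emph{leaves} of $z$. Their union is uniformly close
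to the support of $z$.

For a $d$--chain $w$ in $K$ and a line $\ell$, let $w\otimes\ell$ be the
sum of the cells $c\times e$ with $c$ in $w$ and $e$ on the copy of $\ell$
in $T_c$. This is a cycle if $w$ is a cycle. Indeed, under a collapse each
edge of $\ell$ in the smaller tree is the image of exactly one edge of
$\ell$ in the larger one.

\begin{lemma}\label{lem:three}
Suppose that three nonzero cycles $w_i\otimes\ell_i$ have sum zero. Then
either $\ell_1=\ell_2=\ell_3$, or $w_1=w_2=w_3$ and the $\ell_i$ are the
sides of an ideal triangle.
\end{lemma}
\begin{proof}
Over each simplex, the lines which are present have sum zero. If
$\ell_1=\ell_2\neq\ell_3$, this fails over any simplex of $w_3$. If the
lines are distinct, then over each simplex either none or all of them
are present, and each endpoint occurs twice.
\end{proof}

\section{Projections to lines}\label{sec:proj}

In this section we construct two Lipschitz retractions. We use them to
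bound the number of endpoints of leaves in the image of a twist flat.

\subsection{Lines and sections}
A line in minimal position crosses those lifted spheres which correspond
to its edges in the dual tree. The basepoint selects one of the intervals
into which they cut the line. In terms of trees, this is the map
\[\pr_\ell:X^{(0)}\to X_\ell\]
which sends $(T,v)$ to the vertex closest to $v$ on the copy of $\ell$
in $T$.

A \emph{section} is a choice of a vertex $s(T)$ in each tree $T$ which is
compatible with all collapses. For example, three distinct points of
$\partial F$ have a \emph{centre} in each tree, and these centres form a
section. This is Mosher's construction \cite{Mo96}. A section is an
isometric embedding of $K^{(0)}$. Hence for every vertex $y$ of $X$,
\begin{equation}\label{eq:section}
d_X\big(y,s(\pi y)\big)\leq 2\,d_X(y,s).
\end{equation}
In particular, a ray in a fibre leaves every finite neighbourhood of a
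section. A section with values in $X_\ell$ divides the remaining vertices
of $X_\ell$ into two \emph{sides}, one for each endpoint of $\ell$.

\begin{lemma}\label{lem:proj}
\begin{enumerate}[i)]
\item The map $\pr_\ell$ is a $1$--Lipschitz retraction, and it takes
sections to sections.
\item An edge path in $X_\ell$ which joins the two sides of a section
meets that section.
\item If $m$ is a vertex of a segment $[y,y']$ in a tree $T$, then
$d_X(y,m)\leq2\,d_X(y,y')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Closest point projection in a tree is $1$--Lipschitz, and it commutes with
collapses. This gives i). Collapses weakly preserve the order on $\ell$,
so no edge joins the two sides. This gives ii).

For iii), extend $[y,y']$ to a line $\ell$, and choose a third point of
$\partial F$ so that the resulting triple has centre $m$ in $T$. Let $s$
be its section. By i) and ii), the projection of a geodesic of $X$ from
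$y$ to $y'$ meets $s$. Now apply \eqref{eq:section}.
\end{proof}

\subsection{Twist flats}\label{sec:flats}
Put $I=\{0,\pm1,\dots,\pm(n-1)\}$ and $b_{-i}=b_i^{-1}$. For $i\neq0$ let
$t_i$ be the Nielsen automorphism $b_i\mapsto ab_i$, and let $t_0$ be the
inner automorphism $g\mapsto a^{-1}ga$. These automorphisms commute, and
their product is trivial. Let $A$ be the group which they generate. The
element $\prod t_i^{x_i}$ fixes $a$ and acts by
\begin{equation}\label{eq:twist}
b_i\mapsto a^{x_i-x_0}\,b_i\,a^{x_0-x_{-i}} .
\end{equation}
Thus the differences $x_i-x_j$ are well defined, and $A\cong\Z^{d+1}$.

Abelian subgroups of $\Out(F)$ are undistorted \cite{Al02,Wi16}. The
corresponding fact for $A$ follows by restricting to the axis of $a$.

\begin{lemma}\label{lem:undistorted}
The subgroup $A$ is a Lipschitz retract of $\Gamma$.
\end{lemma}
\begin{proof}
Let $\ell$ be the axis of $a$, ordered in the direction of translation.
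For $i\neq0$ let $s_i$ be the section of the triple
$(a^{-\infty},a^{\infty},b_ia^\infty)$. Define $\theta_i(T,v)$ to be the
largest integer $m$ with $a^m\pr_\ell(T,v)\leq s_i(T)$. The element $a$
translates by at least one edge in every tree, and collapses weakly
preserve the order. So $\theta_i$ changes by at most one along each edge
of $X$. By \eqref{eq:twist}, $\theta_i=x_0-x_i$ on $A$.
\end{proof}

A \emph{wall type} is a pair $\alpha=\{i,j\}\subset I$ with $i\neq\pm j$.
We order it so that $j\neq0$ and put $x_\alpha=x_i-x_j$. The kernel
$A_\alpha\cong\Z^d$ of $x_\alpha$ is generated by the $t_k$ with
$k\neq i,j$. Its cosets are the \emph{walls} of type $\alpha$. We call
$\alpha$ \emph{inner} if $i=0$, and \emph{outer} otherwise. Since $n\geq3$,
\begin{equation}\label{eq:outer}
\bigcap_{\alpha\text{ outer}}A_\alpha=\langle t_0\rangle .
\end{equation}

The flat $A$ branches along each wall. For $u\in\langle a,b_j\rangle$ let
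$\lambda_u$ be the automorphism $b_i\mapsto ub_i$ if $i\neq0$, and
$g\mapsto u^{-1}gu$ if $i=0$. Put $a'=b_jab_j^{-1}$. The elements
$\lambda_a=t_i$ and $\lambda_{a'}$ freely generate a group
$\Lambda_\alpha$. It commutes with $A_\alpha$: the $t_k$ with $k\neq0,j$
fix $a$ and $a'$, and $t_0$ commutes with every automorphism fixing $a$.
So $\Gamma$ contains the direct product $\Lambda_\alpha\times A_\alpha$.

Put $\psi_\alpha=\lambda_{b_j^{-1}}$. Evaluating on $B$ shows that
$\psi_\alpha$ commutes with $t_k$ for $k\neq i,\pm j$, and that
\begin{equation}\label{eq:conj}
\psi_\alpha t_i\psi_\alpha^{-1}=\lambda_{a'},\qquad
\psi_\alpha (t_it_{-j})\psi_\alpha^{-1}=t_{-j}.
\end{equation}
Hence $A'_\alpha=\langle\lambda_{a'}\rangle\times A_\alpha$ equals
$\psi_\alpha A\psi_\alpha^{-1}$. It is at finite Hausdorff distance from
the coset $\psi_\alpha A$, and $A\cap A'_\alpha=A_\alpha$. Signed
permutations of the $b_i$ conjugate the $t_i$ with $i\neq0$ to each other.
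So \eqref{eq:conj} also shows the following.

\begin{lemma}\label{lem:conjugate}
The elements $t_i$ with $i\neq0$, and the products $t_it_j$ with
$i\neq\pm j$, are all conjugate in $\Gamma$.
\end{lemma}

For distinct $\xi,\xi'\in\partial\Lambda_\alpha$, let $Y(\xi,\xi')$ be the
product of $A_\alpha$ with the line from $\xi$ to $\xi'$ in the Cayley
tree of $\Lambda_\alpha$. By a \emph{flat} we mean a left translate of
such a set. The cosets of $A$ and of $A'_\alpha$ are flats. All flats are
uniformly coarsely embedded copies of $\Z^{d+1}$.

\subsection{Images of flats}
Fix $L\geq1$. A constant is \emph{uniform} if it depends only on $n$ and
$L$. Let $f:\Gamma\to\Gamma$ be an $(L,L)$--quasi-isometric embedding. We
regard it as a map to $X$ and write $q=\pi\circ f$.

For a flat $Y$ let $z(Y)$ be the cycle which Lemma~\ref{lem:cycle}
associates to $f|_Y$. We refer to its leaves as the \emph{leaves of $Y$},
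and to half-lines in them as the \emph{rays of $Y$}. The Hausdorff
distance between $f(Y)$ and the union of the leaves is at most a uniform
constant $C_0$. We can extend $f$ over the whole product of the Cayley
tree of $\Lambda_\alpha$ with $\R^d$ at once, and therefore
\begin{equation}\label{eq:sum}
z(Y(\xi_1,\xi_2))+z(Y(\xi_2,\xi_3))+z(Y(\xi_3,\xi_1))=0 .
\end{equation}

\begin{prop}\label{prop:ends}
The leaves of a coset $gA$ have at most $N$ endpoints in total, where $N$
is uniform.
\end{prop}
\begin{proof}
Take finitely many distinct endpoints of leaves, and represent them by
rays from a vertex $o$ in a single tree. These rays lie in a finite
neighbourhood of $f(gA)$. For large $R$ choose a vertex $y_i$ on the
$i$-th ray with $d_X(o,y_i)=R$. The segment $[y_i,y_j]$ contains the
vertex at which the two rays separate. So Lemma~\ref{lem:proj}~iii) gives
$d_X(y_i,y_j)\geq R/3$ once $R$ is large.

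By Lemma~\ref{lem:undistorted}, $f|_{gA}$ is a uniform quasi-isometric
embedding of $\Z^{d+1}$. We obtain points in a Euclidean ball of radius
$CR$ with mutual distances at least $R/C$, where $C$ is uniform. Their
number is uniformly bounded.
\end{proof}

In particular, only finitely many leaves of $gA$ lie over a bounded subset
of $K$. Since rays with different endpoints diverge, we obtain

\begin{cor}\label{cor:ray}
Consider a sequence in $X$ which has bounded steps, tends to infinity and
has bounded image in $K$. If it stays in a finite neighbourhood of
$f(g_1A)\cup\dots\cup f(g_mA)$, then it is at finite Hausdorff distance
from a ray of some $g_iA$.
\end{cor}

\section{Rigid sets of ends}\label{sec:rigid}

This section does not involve quasi-isometries. Let $(T_k)$ be a sequence
of Cayley trees of $F$, with vertices $p_k\in T_k$.

\begin{defi}
A set $R\subset\partial F$ is \emph{rigid at $(p_k)$} if, for each triple
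of distinct points of $R$, the distance between $p_k$ and the centre of
the triple in $T_k$ is bounded in $k$.
\end{defi}

The bound may depend on the triple. Our goal is to show that only few
rigid sets can slide away from each other along a common ray.

\begin{theorem}\label{thm:count}
For $i=1,\dots,m$ let $R_i$ be rigid at $(p^i_k)$. Suppose that
$d_{T_k}(p^i_k,p^j_k)\to\infty$ for $i\neq j$. Suppose also that every
neighbourhood of some point $\eta\in\partial F$ contains uncountably many
points of each $R_i$. Then $m\leq2n-2$.
\end{theorem}

We first replace rigid sets by subgroups, and then count Dehn twists.

\subsection{Limit trees}
Limits and bounds in $k$ are now understood along a fixed nonprincipal
ultrafilter. Let $V<F$ be finitely generated and non-cyclic, with basis
$S$. For a point $o$ of a $V$--tree put $\vol(S,o)=\sum_{s\in S}d(o,so)$.

For $o\in T_k$, the orbit map from the Cayley tree of $(V,S)$ to $T_k$
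sends each geodesic into the $\vol(S,o)$--neighbourhood of the geodesic
with the same endpoints. This is the bounded cancellation lemma
\cite{BFH97}. Consequently, if a triple in $\partial V$ has centre $g$ in
the Cayley tree of $(V,S)$ and centre $m_k$ in $T_k$, then
\begin{equation}\label{eq:bcc}
d(go,m_k)\leq\vol(S,o).
\end{equation}

Let $\mu_k(V)$ be the minimum of $\vol(S,\cdot)$ on the vertices of $T_k$,
attained at $o_k$. Up to a bounded factor it does not depend on $S$. If
$\mu_k(V)\to\infty$, the pointed trees $(T_k,o_k)$, rescaled by
$1/\mu_k(V)$, converge to a complete $\R$--tree $\mathcal Y$ on which $V$
has no global fixed point. The minimal subtree $\mathcal T$ is \emph{very
small} \cite{CL95}: arc stabilizers are trivial or maximal cyclic, and
tripod stabilizers are trivial. We need four facts about a minimal very
small $V$--tree $\mathcal T$ and its metric completion
$\overline{\mathcal T}$.
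\begin{enumerate}[(T1)]
\item Point stabilizers have rank at most the rank of $V$ \cite{GL95}.
Since arc stabilizers are cyclic, this also holds in
$\overline{\mathcal T}$.
\item There is a simplicial $V$--tree $\mathcal S$ with trivial or maximal
cyclic edge stabilizers from which $\mathcal T$ is built as follows. Each
edge becomes an arc of positive length. Each vertex $v$ becomes a subtree
$\mathcal T_v$, possibly a point, on which the finitely generated
stabilizer $V_v$ acts with dense orbits. Nondegenerate arcs in
$\mathcal T_v$ have trivial stabilizer. See \cite{Le94} and the summary in
\cite[Section~1.1]{BH15}.
\item If $\mathcal T$ has dense orbits, then $\vol(S,o)$ can be made
arbitrarily small by the choice of $S$ and $o\in\mathcal T$. Moreover,
there is a map $Q:\partial V\to\overline{\mathcal T}\cup\partial\mathcal T$
with the following property for all $S$ and $o$. As $g$ runs along a ray
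to $\xi$ in the Cayley tree of $(V,S)$, the points $go$ either converge to
$Q(\xi)\in\partial\mathcal T$, or eventually stay within $2\vol(S,o)$ of
$Q(\xi)\in\overline{\mathcal T}$ \cite{LL03}.
\item If $\mathcal T$ has dense orbits and $p\in\overline{\mathcal T}$,
then $Q^{-1}(p)-\partial\Stab(p)$ consists of finitely many orbits of
$\Stab(p)$. This is part of the bound on the $Q$--index due to Coulbois
and Hilion \cite{CH14}.
\end{enumerate}

If a finitely generated non-cyclic subgroup $V'<V$ fixes a point of
$\mathcal Y$, then $\mu_k(V')/\mu_k(V)\to0$. The next lemma shows that this
cannot be repeated indefinitely. The idea is that of the finite rank of
the valuations of Morgan and Shalen \cite{MS84}.

\begin{lemma}\label{lem:scales}
There is no infinite sequence of finitely generated non-cyclic subgroups
$V_i<F$ with $\mu_k(V_i)\to\infty$ and $\mu_k(V_{i+1})/\mu_k(V_i)\to0$ for
all $i$.
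\end{lemma}
\begin{proof}
Otherwise choose $g_i\in V_i$ hyperbolic in the limit tree of $V_i$. Its
translation length in $T_k$ is comparable to $\mu_k(V_i)$. Let
$\rho_k:F\to\mathrm{SL}_2(\R)$ send the basis defining $T_k$ to a fixed
basis of a Schottky group. Then $\log|\mathrm{tr}\,\rho_k(g_i)|$ is also
comparable to $\mu_k(V_i)$.

The trace of $g_i$ is a polynomial in the $4n$ matrix entries of the images
of $B$. So the traces of $g_0,\dots,g_{4n}$ satisfy a nonzero polynomial
relation which is independent of $k$. But its lexicographically largest
monomial dominates all others as $k\to\infty$, a contradiction.
\end{proof}

\subsection{Acquiring a subgroup}

\begin{lemma}\label{lem:subgroup}
Let $R$ be uncountable and rigid at $(p_k)$. Then there is a finitely
generated subgroup $H<F$ such that $R-\partial H$ is countable and
$d(p_k,hp_k)$ is bounded for each $h\in H$.
\end{lemma}
\begin{proof}
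Say that a finitely generated subgroup $V$ \emph{carries} $R$ if
$R-\partial V$ is countable. Such a group is not cyclic. Applying
\eqref{eq:bcc} to one triple in $R\cap\partial V$ shows that
$d(p_k,o_k)/\mu_k(V)$ is bounded. So if $\mu_k(V)$ is bounded, we can take
$H=V$.

Otherwise the $p_k$ converge to a point $p\in\mathcal Y$. We show that $R$
is then carried by a subgroup of $V$ which fixes a point of $\mathcal Y$.
Starting from $V=F$ and iterating, this proves the lemma by
Lemma~\ref{lem:scales}.

Let $U\leq V$ be finitely generated with basis $S$, and let
$o\in\mathcal Y$. If $g$ is the centre of a triple of $R\cap\partial U$ in
the Cayley tree of $(U,S)$, then rigidity and \eqref{eq:bcc} give
\begin{equation}\label{eq:near}
d(go,p)\leq\vol(S,o).
\end{equation}
All but countably many points $\xi$ of $R\cap\partial U$ are not isolated
in this set. For such a point, the ray to $\xi$ contains infinitely many
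centres $g$ of this kind.

Suppose first that $\mathcal T$ has dense orbits. Take $U=V$ and let
$\vol(S,o)$ tend to zero. By (T3) and \eqref{eq:near}, $Q(\xi)=p$ for every
non-isolated $\xi\in R\cap\partial V$. By (T1) and (T4), the group
$\Stab(p)$ carries $R$.

In general we use the tree $\mathcal S$ from (T2). We claim that each
non-isolated $\xi\in R\cap\partial V$ lies in some $\partial V_v$. Map a
Cayley tree of $V$ equivariantly to $\mathcal S$, and follow the image of
the ray to $\xi$. The preimage of an edge midpoint is cocompact under the
edge stabilizer. So the claim holds if some midpoint is crossed infinitely
often. Otherwise orient each edge towards the side on which the image
eventually stays. By \eqref{eq:near} the image returns infinitely often to
a bounded set, and hence all edges point towards a vertex $v$. The image
then returns infinitely often to the union of the half-edges at $v$. The
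preimage of this union is cocompact under $V_v$, so $\xi\in\partial V_v$.

If $\partial V_v$ contains three points of $R$, apply \eqref{eq:near} with
$U=V_v$ and $o\in\mathcal T_v$. By (T3), $p$ lies in the closure of
$\mathcal T_v$. This is possible for only one vertex $v$. As $\mathcal S$
is countable, this $V_v$ carries $R$. Either it fixes a point, or its
minimal subtree has dense orbits and the first case applies to it.
\end{proof}

\subsection{Counting twists}

\begin{lemma}\label{lem:twists}
Let $H_1,\dots,H_m<F$ be finitely generated and non-cyclic, with a common
element $c\neq1$. Suppose that an automorphism $\varphi$ of $F$ acts on
each $H_i$ as conjugation by an element $u_i$, and that the $u_i$ are
distinct. Then $m\leq2n-2$.
\end{lemma}
\begin{proof}
We may assume that $m\geq2$ and, after composing with an inner
automorphism, that $u_1=1$. Then $\varphi$ fixes $c$. So the $u_i$ lie in
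the maximal cyclic subgroup containing $c$, and $\varphi$ fixes them.
Thus $\varphi^k$ acts on $H_i$ as conjugation by $u_i^k$.

Let $T_k$ be the Cayley tree of $B$ with the action twisted by $\varphi^k$.
Since $H_i$ is not cyclic, a basis $S_i$ of $H_i$ satisfies
\[\vol(S_i,o)\asymp 1+d(o,u_i^k)\qquad(o\in T_k),\]
with constants independent of $k$. For $i\neq j$ the distance
$d(u_i^k,u_j^k)$ is comparable to $k$. So if $V$ is finitely generated and
contains all $H_i$, then $k/\mu_k(V)$ is bounded. Moreover, $u_i^k$
converges in the limit tree of $V$ to the unique fixed point $y_i$ of
$H_i$. In particular $y_i\in\mathcal T$.

Start with $V=F$. If $k/\mu_k(V)\to0$, all $y_i$ coincide, and we replace
$V$ by the stabilizer of this point. By (T1) and Lemma~\ref{lem:scales} we
arrive at a group $V$ of rank $r\leq n$ for which $\mu_k(V)$ is comparable
to $k$. Now the $y_i$ are distinct.

They are fixed by $c$, and so they lie on an arc. By (T2) they define
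distinct vertices on a segment of $\mathcal S$, which we number in order.
Each edge of this segment has as stabilizer the maximal cyclic subgroup
$\langle c_0\rangle$ of $V$ containing $c$. This subgroup is its own
normalizer, and hence these edges lie in different orbits.

Choose one edge between $y_i$ and $y_{i+1}$ for each $i<m$. The Dehn twists
about these edges commute in $\Out(V)$. With suitable signs, their product
with exponents $e_1,\dots,e_{m-1}$ has a representative which acts on
$H_i$ as conjugation by $c_0^{e_1+\dots+e_{i-1}}$. The $H_i$ have trivial
centralizers, so this representative is inner only if all $e_i$ vanish.
Thus $\Out(V)$ contains $\Z^{m-1}$. Its virtual cohomological dimension is
$2r-3$ \cite{CV86}, and therefore $m\leq2n-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $H_i$ be the subgroup given by Lemma~\ref{lem:subgroup} for $R_i$. It
is not cyclic, and the closed set $\partial H_i$ contains $\eta$. A ray to
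$\eta$ therefore stays in a finite neighbourhood of each $H_i$. So the
intersection of the $H_i$ is infinite.

Let $T_k$ be the Cayley tree of the basis $\Phi_k(B)$, and view $p_k^i$ as
an element of $F$. For each generator $h$ of $H_i$, the element
$\Phi_k^{-1}\big((p^i_k)^{-1}hp^i_k\big)$ has bounded length. Pass to a
subsequence on which all these elements are constant. For two indices
$k,l$ of this subsequence, $\varphi=\Phi_l\Phi_k^{-1}$ acts on $H_i$ as
conjugation by $u_i=\varphi(p^i_k)(p^i_l)^{-1}$. The equality $u_i=u_j$ is
equivalent to
\[\Phi_k^{-1}\big((p^j_k)^{-1}p^i_k\big)
 =\Phi_l^{-1}\big((p^j_l)^{-1}p^i_l\big).\]
The right hand side has length $d_{T_l}(p^i_l,p^j_l)$. So for fixed $k$ and
large $l$ the $u_i$ are distinct, and Lemma~\ref{lem:twists} applies.
\end{proof}

\section{Walls and fibres}\label{sec:walls}

In this section we prove Theorem~\ref{fibres}. The main step is to show
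that the leaves of $A$ run in the direction of $t_0$. A priori, leaves may
have several different endpoints, and they may follow a wall for a long
time before crossing it. We remove both difficulties by passing to limits.

Let $\Omega$ be the set of $(L,L)$--quasi-isometric embeddings
$f:\Gamma\to\Gamma$ with $f(1)=1$. It is compact for pointwise
convergence, and $\Gamma$ acts on it continuously by
$f^g(x)=f(g)^{-1}f(gx)$. For $H<\Gamma$, an \emph{$H$--limit} of $f$ is an
element of the closure of its $H$--orbit.

\subsection{Tangent and transverse walls}
Call a flat $Y$ \emph{straight} for $f$ if $z(Y)=w\otimes\ell$ for a single
line $\ell$. If $f(Y)$ lies in some finite neighbourhood of $X_\ell$, then
all leaves are copies of $\ell$, so $Y$ is straight. Conversely, if $Y$ is
straight, then $f(Y)$ lies in the $C_0$--neighbourhood of $X_\ell$. A
sequence of lines, or of sections, which meet a bounded subset of $X$ has
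a convergent subsequence. Hence straightness of $Y$ is a closed condition
on $f$.

\begin{defi}
A wall type $\alpha$ is \emph{tangent} for $f$ if for every $r$
\[\sup\{|x_\alpha(g)-x_\alpha(g')| : g,g'\in A,\
d_K(q(g),q(g'))\leq r\}<\infty.\]
It is \emph{transverse} for $f$ if all flats $Y(\xi,\xi')$ in
$\Lambda_\alpha\times A_\alpha$ are straight and $f(A_\alpha)$ lies in a
finite neighbourhood of a section.
\end{defi}

To evaluate $x_i-x_j$ at a vertex $y$ of a leaf of $A$, we choose $g\in A$
with $d_X(f(g),y)\leq C_0$. The result is well defined up to a uniform
error. If $\alpha$ is tangent, then $x_\alpha$ is bounded on each ray of
$A$. If $\alpha$ is transverse, it is unbounded on each ray by
\eqref{eq:section}.

\begin{lemma}\label{lem:transverse}
Let $\alpha$ be transverse. Then there are a chain $w$ and an injection
$h:\partial\Lambda_\alpha\to\partial F$ such that
$z(Y(\xi,\xi'))=w\otimes(h(\xi),h(\xi'))$ for all $\xi\neq\xi'$.

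Moreover, let a triple in $\partial\Lambda_\alpha$ have centre $u$, and let
$s$ be the section of its image under $h$. Then $f(uA_\alpha)$ lies in a
uniform neighbourhood of $s$, and $s(q(A))$ lies in a uniform
neighbourhood of $f(uA_\alpha)$.
\end{lemma}
\begin{proof}
A triple with centre $u$ defines three flats whose coarse intersection is
$uA_\alpha$. By \eqref{eq:sum}, Lemma~\ref{lem:three} applies to their
cycles. Suppose that the three lines were equal. Then the copy of this
line in $q(u)$ would stay close to the images of all three flats, and so
to $f(uA_\alpha)$. This is impossible, because $f(uA_\alpha)$ is at finite
Hausdorff distance from $f(A_\alpha)$ and hence stays close to a section.

So for every triple the three chains agree and the three lines form a
triangle. For fixed $\xi$, the lines of the flats $Y(\xi,\xi')$ form an
infinite family of pairwise intersecting two-element subsets of
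$\partial F$. Such a family has a unique common point, which we call
$h(\xi)$. The first assertion follows.

A point of $f(uA_\alpha)$ is uniformly close, in its own tree, to all
three sides of the triangle. So it is uniformly close to the centre.
Conversely, each $T\in q(A)$ is uniformly close to the support of $w$. Thus
$s(T)$ is uniformly close to a leaf of each of the three flats, and hence
to $f(uA_\alpha)$.
\end{proof}

The constants in this lemma are uniform over all walls of type $\alpha$ in
$A$. Therefore a wall type which is transverse for $f$ is transverse for
every $A$--limit of $f$. For tangent types the same is clear from the
definition.

\begin{prop}\label{prop:few}
At most $2n-2$ wall types are transverse for a given $f\in\Omega$.
\end{prop}
\begin{proof}
We may assume that there is a transverse type, so that
$z(A)=w\otimes\ell$. For each transverse type $\alpha$ let $R_\alpha$ be
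the image of the map $h$ from Lemma~\ref{lem:transverse}. Let $s_\alpha$ be
the section which that lemma assigns to some triple with centre $1$. We
verify the assumptions of Theorem~\ref{thm:count}.

Since $f(A_\alpha)$ is close to a section, Lemma~\ref{lem:undistorted}
shows that $q|_{A_\alpha}$ is a quasi-isometric embedding. So
$q(A_\alpha)$ has growth of degree $d$ in $K$, whereas
$q(A_\alpha\cap A_\beta)$ has growth of degree $d-1$ for
$\beta\neq\alpha$. Hence there are Cayley trees $T_k\in q(A)$ whose
distance to $q(A_\alpha\cap A_\beta)$ tends to infinity for all distinct
transverse $\alpha,\beta$. Put $p^\alpha_k=s_\alpha(T_k)$. This vertex is
uniformly close to $f(A_\alpha)$. If $d(p^\alpha_k,p^\beta_k)$ were
bounded on a subsequence, these vertices would stay close to
$f(A_\alpha\cap A_\beta)$. So $d(p^\alpha_k,p^\beta_k)\to\infty$.

Let $s$ be the section of a triple in $R_\alpha$. By
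Lemma~\ref{lem:transverse}, the vertices $s(T_k)$ stay at bounded distance
from some $f(uA_\alpha)$, hence from $f(A_\alpha)$, and hence from
$s_\alpha$. By \eqref{eq:section}, $R_\alpha$ is rigid at $(p^\alpha_k)$.

Finally, let $y$ be a vertex on a fixed leaf of $A$. It is within $C_0$ of
$f(uA_\alpha)$ for some $u\in\langle\lambda_a\rangle$. There are
uncountably many $\xi\in\partial\Lambda_\alpha$ for which
$(\lambda_a^{-\infty},\lambda_a^{\infty},\xi)$ has centre $u$. By
Lemma~\ref{lem:transverse}, all corresponding points $h(\xi)$ branch off
the leaf uniformly close to $y$. Let $y$ tend to an endpoint $\eta$ of
$\ell$. It follows that each neighbourhood of $\eta$ contains uncountably
many points of $R_\alpha$.
\end{proof}

\subsection{Passing to limits}
We next show that each wall type becomes tangent or transverse in a
suitable limit. The reason is that a leaf can only depart from a wall near
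one of boundedly many sections.

\begin{lemma}\label{lem:exit}
For every $r$ there is a number $C=C(n,L,r)$ with the following property.
For $f\in\Omega$ and a wall $W\subset A$ there is a set of at most
$(2N)^3$ sections such that the following holds. If a segment of a leaf of
$A$ starts within distance $r$ of $f(W)$ and ends at distance more than
$C$ from $f(W)$, then it contains a vertex within distance $C$ of both
$f(W)$ and one of these sections.
\end{lemma}
\begin{proof}
Write $W=gA_\alpha$. The flats $A$ and $gA'_\alpha$ have coarse
intersection $W$, and $z(gA'_\alpha)=z(g\psi_\alpha A)$. By
Proposition~\ref{prop:ends} their leaves have at most $2N$ endpoints. We
take the sections of all triples of these points.

Let the segment start at $y$ and lie on the line $\ell$ in the tree $T$.
All bounds below depend only on $n,L,r$. The vertex $y$ is close to a leaf
of $gA'_\alpha$. The copy $\ell'$ of this leaf in $T$ stays close to
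$f(gA'_\alpha)$, and it passes within a bounded distance $\rho$ of $y$ in
$T$. The vertices of $\ell$ within distance $\rho$ of $\ell'$ form an
interval which contains $y$ and stays close to $f(W)$. If $C$ is large,
the segment leaves this interval. It does so within distance $\rho$ of
the projection to $\ell$ of an endpoint of $\ell'$. This projection is the
centre of one of our triples.
\end{proof}

We also need a version of a pigeonhole principle of Brown \cite{Br71}.

\begin{lemma}\label{lem:brown}
Let $B_k$ be balls in a metric space with radii tending to infinity, each
coloured with at most $M$ colours. After passing to a subsequence, there
are a number $r$ and balls $B'_k\subset B_k$ with radii tending to
infinity, such that every point of $B'_k$ is within distance $r$ of a
point of $B_k$ which has the colour of the centre of $B'_k$.
\end{lemma}
\begin{proof}
Choose a colour. Suppose that for some $r$ and infinitely many $k$, each
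point of the concentric ball of half the radius is within $r$ of this
colour. Then we take $B'_k$ about a point of this colour near the centre.
Otherwise a subsequence of the $B_k$ contains balls with radii tending to
infinity which miss the colour, and we conclude by induction on $M$.
\end{proof}

\begin{prop}\label{prop:limits}
Let $f\in\Omega$ and let $\gamma$ be a ray of $A$.
\begin{enumerate}[i)]
\item There is an $A$--limit of $f$ for which every type $\alpha$ with
$x_\alpha$ bounded on $\gamma$ is tangent.
\item If $x_\alpha$ is unbounded on $\gamma$, then there is an $A$--limit
of $f$ for which $\alpha$ is transverse.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\eta$ be the endpoint of $\gamma$. Over a bounded subset of $K$ there
are only finitely many leaves. So for each $R$, all leaves which pass
within distance $R$ of a sufficiently distant vertex of $\gamma$ have
endpoint $\eta$, and near this vertex they agree with copies of the leaf
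containing $\gamma$.

i) Choose $g_k\in A$ so that $f(g_k)$ tends to infinity within distance
$C_0$ of $\gamma$, and let $f'$ be a limit of the maps $f^{g_k}$. Let
$x_\alpha$ be bounded on $\gamma$. Then it is bounded on every ray of $A$
with endpoint $\eta$. Such a ray comes within $C_0$ of the images of only
finitely many walls of type $\alpha$. It eventually stays away from all
sections which Lemma~\ref{lem:exit} assigns to these walls. Hence the
oscillation of $x_\alpha$ on some subray is uniformly bounded.

Now let $g,g'\in A$ with $d_K(\pi f'(g),\pi f'(g'))\leq r$. For large $k$,
both $f(g_kg)$ and $f(g_kg')$ are within $C_0$ of such subrays. Therefore
both are within $r+3C_0$ of a single one. This bounds
$|x_\alpha(g)-x_\alpha(g')|$ in terms of $r$.

\medskip
ii) We proceed in three steps.

\emph{Step 1: There is an $A$--limit for which $A$ is straight and
$s(q(A))$ lies in a finite neighbourhood of $f(A_\alpha)$, for some
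section $s$.}

Let $Z\subset K^{(0)}$ be the set of trees which contain a leaf with
endpoint $\eta$. Let $B_k$ be the ball of radius $k$ in $Z$ about the tree
of $\gamma$. In each tree of $B_k$ choose a ray of $A$ with endpoint
$\eta$. We choose these rays so far out that the observation at the
beginning of the proof applies within distance $k$ of each of their
vertices.

These finitely many rays are at finite Hausdorff distance from $\gamma$.
So $x_\alpha$ is unbounded above on all of them, or unbounded below on all
of them. Thus there is a wall $W_k\subset A$ of type $\alpha$ such that
each ray passes uniformly close to $f(W_k)$ and later moves arbitrarily far
away from it. By Lemma~\ref{lem:exit} and \eqref{eq:section}, we can colour
each $T\in B_k$ by one of at most $(2N)^3$ sections, whose value at $T$ is
uniformly close to $f(W_k)$ and to the chosen ray.

Apply Lemma~\ref{lem:brown}. Let $T_k$ be the centre of $B'_k$ and let
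$s_k$ be its colour. Then $s_k(B'_k)$ lies in a neighbourhood of $f(W_k)$
whose size is independent of $k$. Choose $g_k\in W_k$ with $f(g_k)$
uniformly close to $s_k(T_k)$. For fixed $g\in A$ and large $k$, the vertex
$f(g_kg)$ is within $C_0$ of a copy of the leaf containing $\gamma$, in a
tree of $B'_k$. So a limit of the maps $f^{g_k}$ and of the sections
$f(g_k)^{-1}s_k$ is as required. We replace $f$ by this limit and write
$z(A)=w\otimes\ell$.

\medskip
\emph{Step 2: The set $f(A_\alpha)$ lies in a finite neighbourhood of a
section.}

Replacing $s$ by $\pr_\ell\circ s$, we may assume that $s$ has values in
$X_\ell$. Put $\hat f=\pr_\ell\circ f$. On $A$ this map is at bounded
distance from $f$.

Let $g,g'$ be adjacent in $A\cong\Z^{d+1}$, and suppose that $\hat f(g)$
and $\hat f(g')$ do not lie in a common side of $s$. By
Lemma~\ref{lem:proj}~ii) and \eqref{eq:section}, $f(g)$ is then at bounded
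distance from $s(q(g))$. So $g$ is at bounded distance from $A_\alpha$. It
follows that for large $R$, each of the half-spaces $\{x_\alpha>R\}$ and
$\{x_\alpha<-R\}$ is mapped by $\hat f$ into a single side.

These two sides are different. Indeed, both rays of a leaf leave every
neighbourhood of $s$. So the preimage of each side contains arbitrarily
large balls of $A$, and these do not fit into $\{|x_\alpha|\leq R\}$.
Through each point of $A_\alpha$ there is a path of bounded length which
joins the two half-spaces. Applying Lemma~\ref{lem:proj}~ii) to its image
completes the step.

\medskip
\emph{Step 3: There is an $A_\alpha$--limit for which all flats
$Y(\xi,\xi')$ are straight.}

The conclusion of Step~2 passes to $A_\alpha$--limits. We may therefore
assume that $f$ lies in a minimal nonempty closed $A_\alpha$--invariant set
$\Omega_0\subset\Omega$, all of whose elements satisfy it.

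First let $Y$ be the flat of a line in the Cayley tree of $\Lambda_\alpha$
which is covered by finitely many cosets of $\langle\lambda_a\rangle$ and
$\langle\lambda_{a'}\rangle$. By Corollary~\ref{cor:ray}, the leaves of $Y$
are copies of finitely many lines. The wall $A_\alpha$ lies in a finite
neighbourhood of $Y$. So we can colour each $g\in A_\alpha$ by the line of
a leaf passing at bounded distance from $f(g)$. The copy of this line in
$q(g)$ stays at bounded distance from $f(Y)$.

Apply Lemma~\ref{lem:brown}, translate the centres of the balls to the
identity, and pass to a limit. We obtain $f'\in\Omega_0$ and a line $\ell'$
whose copies in all trees $\pi f'(g)$, $g\in A_\alpha$, lie in a fixed
finite neighbourhood of $f'(Y)$. By Step~2, $\pi f'$ is a coarse embedding
of $A_\alpha\cong\Z^d$ into $K$. Let $w'$ be its cycle. Then
$w'\otimes\ell'$ is a nonzero cycle in a finite neighbourhood of $f'(Y)$.
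By the uniqueness in Lemma~\ref{lem:cycle}, $Y$ is straight for $f'$.
Straightness of $Y$ is a closed $A_\alpha$--invariant condition. By
minimality, $Y$ is straight for $f$.

An arbitrary flat $Y(\xi,\xi')$ is a limit of flats of the above kind
through a common point. A subsequence of their lines converges to a line
$\ell''$, and $f(Y(\xi,\xi'))$ lies in the $C_0$--neighbourhood of
$X_{\ell''}$. So this flat is straight as well.
\end{proof}

\subsection{The direction of the leaves}

\begin{prop}\label{prop:direction}
For every $f\in\Omega$ the flat $A$ is straight, and its leaves are at
finite Hausdorff distance from $f(\langle t_0\rangle)$.
\end{prop}
\begin{proof}
Let $\mathcal G$ be the graph with vertex set $I$ whose edges are the wall
types. It is the complete graph on $2n-1$ vertices with the edges
$\{i,-i\}$ removed.

Call $f$ \emph{decided} if every type is tangent or transverse. By
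repeated use of Proposition~\ref{prop:limits}, each $f$ has a decided
$A$--limit. For decided $f$, fix a ray of $A$ and write $i\sim j$ if
$x_i-x_j$ is bounded on it. This equivalence relation on $I$ has at least
two classes, since the ray is unbounded. The edges of $\mathcal G$ between
different classes are the transverse types. By Proposition~\ref{prop:few}
there are at most $2n-2$ of them.

We first claim that there is no $f\in\Omega$ for which $q$ is bounded on
one half of the cyclic group $\langle t_0t_1\rangle$. Otherwise, by
Corollary~\ref{cor:ray}, the image of this half is at finite Hausdorff
distance from a ray of $A$. Proposition~\ref{prop:limits}~i) then yields a
decided limit for which all edges inside $\{0,1\}$ and inside its
complement are tangent. Both sets span connected subgraphs of
$\mathcal G$, so they are the two classes. The number of edges between
them is
\[(2n-3)+(2n-4)>2n-2,\]
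as $n\geq3$. This proves the claim. Applying it to the maps $f^g$ shows
that it also holds for all conjugates of $t_0t_1$.

Next suppose that $x_\alpha$ is unbounded on a ray of $A$ for some outer
type $\alpha$. Pass to a decided limit for which $\alpha$ is transverse.
A subset of $I$ with $s\leq n-1$ elements is joined to its complement by
at least $s(2n-2-s)$ edges. Equality holds only if the subset contains
neither $0$ nor a pair $\{i,-i\}$. In particular, at least $2n-3$ edges
leave each class. Since $\frac32(2n-3)>2n-2$, there are exactly two
classes.

Let $S$ be the smaller class. If $|S|\geq2$, then $2(2n-4)\leq2n-2$. In
this case $n=3$ and $S=\{i,j\}$ with $i\neq\pm j$. If $S=\{i\}$, then
$i\neq0$ because $\alpha$ is outer. The ray is at finite Hausdorff distance
from the image of one half of the cyclic group generated by
$\prod_{i\in S}t_i$. In both cases this element is conjugate to $t_0t_1$ by
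Lemma~\ref{lem:conjugate}, which contradicts the claim.

Hence $x_\alpha$ is bounded on every ray of $A$ for all outer $\alpha$. By
\eqref{eq:outer}, every ray is at finite Hausdorff distance from the image
of one of the two halves of $\langle t_0\rangle$. Thus the leaves have only
two endpoints, one for each half.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibres}]
Apply Proposition~\ref{prop:direction} to the maps $f^g$. We obtain
$z(gA)=w(g)\otimes\ell(g)$, where the copies of $\ell(g)$ are at finite
Hausdorff distance from $f(g\langle t_0\rangle)$.

We first show that $w(g)$ depends only on the coset $g\,\Inn(F)$. The group
$\Inn(F)$ is generated by $t_0\in A$ and the $\psi_\alpha$ with $\alpha$
inner. For such an $\alpha$, the flats $gA$ and $gA'_\alpha$ consist of
four half-flats with common boundary $gA_\alpha$. Each half-flat contains
one half of $g\langle\lambda_a\rangle$ or of $g\langle\lambda_{a'}\rangle$.
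The images of these halves are at finite Hausdorff distance from rays with
four distinct endpoints.

Consider the flat formed by any two of the half-flats. By
Corollary~\ref{cor:ray}, the endpoints of its leaves are among these four
points. The two points which belong to the other half-flats do not occur,
since their rays leave every neighbourhood of the image of this flat. So
all six such flats are straight, with distinct lines. By \eqref{eq:sum} and
Lemma~\ref{lem:three} they have the same chain in $K$. Thus
$w(g\psi_\alpha)=w(g)$.

Now let $g'\in g\,\Inn(F)$, and let $\psi$ be the identity or
$\psi_\alpha$ with $\alpha$ outer. Then $\psi$ commutes with $t_0$, and so
$\ell(g\psi)=\ell(g)$. The tree $q(g')$ is uniformly close to the support
of $w(g'\psi)=w(g\psi)$. Hence the copy of $\ell(g)$ in $q(g')$ lies in a
uniform neighbourhood of $f(g\psi A\psi^{-1})$ for each of these $\psi$. By
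\eqref{eq:outer}, it lies in a uniform neighbourhood of
$f(g\langle t_0\rangle)$. It follows this set to infinity in both
directions, so it passes uniformly close to $f(g)$. Therefore
$d_K(q(g),q(g'))$ is uniformly bounded.
\end{proof}

\section{Recovering an automorphism}\label{sec:auto}

By Theorem~\ref{fibres}, a quasi-isometry of $\Gamma$ induces a
homeomorphism of $\partial F$. To identify it with an automorphism we use
the following description of $F$ as a group of homeomorphisms.

\begin{prop}\label{prop:uniform}
Let $\kappa$ be a homeomorphism of $\partial F$. Suppose that for every
basis of $F$ it is induced by a quasi-isometry of the Cayley tree, with
constants independent of the basis. Then $\kappa\in F$.
\end{prop}
\begin{proof}
Fix a basis and a letter $b$ of it, and let $J$ be the subgroup generated
by the other letters. For a letter or inverse letter $s$, let
$U_s\subset\partial F$ be the set of infinite words beginning with $s$. We
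first show that $V=\kappa(U_b)$ is a translate of $U_b$ or of its
complement.

For $u,u'\in J$ let $T_{u,u'}$ be the Cayley tree of the basis in which $b$
is replaced by $u^{-1}bu'$. It consists of a copy of the Cayley tree of $J$
on each coset $gJ$, and of edges $e_g$ from $gu$ to $gbu'$ for $g\in F$.
Collapsing these copies gives a tree $\mathcal S$ which does not depend on
$u,u'$. The edge $e_g$ always cuts off the set $gU_b$. By assumption there
is a number $C$ such that each $T_{u,u'}$ contains a ball $B_{u,u'}$ of
radius $C$ which meets all lines from $V$ to its complement. We use below
that a subtree which meets each of finitely many intersecting lines also
meets their intersection.

We claim that each set $g\,\partial J$ is contained in $V$ or disjoint from
$V$. Otherwise we may assume after a translation that this fails for
$\partial J$. As $V$ is open and closed, the tree of $J$ contains two
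disjoint lines, one with both endpoints in $V$ and one with both endpoints
outside $V$. Let $\sigma$ be the shortest segment joining them. Every
$B_{u,1}$ meets $\sigma$. Choose $g\in J$ so close to $V\cap\partial J$
that $gU_b\subset V$. Choose $g'\in J$ at distance more than $2C$ from
$\sigma$, on the ray from $\sigma$ to a point $\zeta\in\partial J-V$. For
$u=g^{-1}g'$ the edge $e_g$ is attached at $g'$. So a line from $gU_b$ to
$\zeta$ misses $B_{u,1}$, which proves the claim.

Colour the vertex $gJ$ of $\mathcal S$ according to whether $g\,\partial J$
lies in $V$. The union of the sets $g\,\partial J$ is dense. So both
colours occur, and the colouring determines $V$. If the endpoints of $e_g$
have different colours, then every $B_{u,u'}$ meets $e_g$.

On the other hand, the distance in $T_{u,u'}$ between two distinct edges of
$\mathcal S$ is unbounded as $u,u'$ vary. It suffices to check this for two
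edges at the vertex $J$. Their attaching points have the form $gu,g'u'$, or
the form $gu,g'u$ or $gu',g'u'$ with $g\neq g'$. As $J$ is non-abelian,
their distance is unbounded in each case. Hence exactly one edge of
$\mathcal S$ has endpoints of different colours, and $V$ is as asserted.

This applies to $\kappa^{\pm1}\circ g$ for all $g\in F$ as well. So on
every Cayley tree, $\kappa$ is induced by a simplicial automorphism which
preserves edge labels up to inversion. It remains to see that no label is
inverted. Composing with elements of $F$ on both sides, we only have to
treat the edges at the vertex $1$, assuming that this vertex is fixed.

Let $s'\neq s^{\pm1}$. The set $U_s\cup U_{s'}$ is cut off by an edge in
the Cayley tree of a basis obtained by a Nielsen move. So its image
$U_{s^{\pm1}}\cup U_{s'^{\pm1}}$ is a translate of it or of its complement.
For each of these sets, $1$ is the only vertex which lies on all lines from
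the set to its complement. Hence the translation is trivial. The complement
is a union of $2n-2>2$ sets of the form $U_t$, and so it is not the image.
Thus $\kappa(U_s)=U_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f$ be an $(L,L)$--quasi-isometry of $\Gamma$. Apply
Theorem~\ref{fibres} to $f$ and to a quasi-inverse. For each $g\in\Gamma$,
the restriction of $f$ to $g\,\Inn(F)$ is then uniformly close to a coarse
equivalence $f_g$ from the Cayley tree of $g(B)$ to that of $f(g)(B)$.
Trees are geodesic spaces, so $f_g$ is a uniform quasi-isometry. Any two
fibres have finite Hausdorff distance, and closest point maps between them
induce the identity of $\partial F$. Hence all $f_g$ induce the same
homeomorphism $h$ of $\partial F$.

For $\gamma\in F$, the homeomorphism $h^{-1}\gamma h$ is induced by the
uniform quasi-isometries $f_g^{-1}\gamma f_g$. By
Proposition~\ref{prop:uniform} it lies in $F$. The same argument applies to
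the quasi-inverse, so conjugation by $h$ is an automorphism $\Phi$ of $F$.
The homeomorphism $\Phi^{-1}h$ commutes with $F$. It therefore fixes the
dense set of attracting fixed points, and it is the identity.

Replacing $f$ by $\Phi^{-1}f$, we may assume that $h$ is the identity. Then
$\gamma f_g$ and $f_g\gamma$ are uniform quasi-isometries between Cayley
trees with the same boundary map, so they are uniformly close. Each
$\gamma\in g(B)$ moves the vertex $g$ by one. Hence it moves the vertex
$f(g)$ by a uniformly bounded amount. In other words, the automorphism
$f(g)^{-1}g$ sends the letters of $B$ to words of uniformly bounded length.
There are only finitely many such automorphisms, and so $f$ is uniformly
close to the identity.

For uniqueness, note that quasi-isometries at finite distance induce the
same map $h$, and that left translation by $\Phi$ induces the boundary map
of $\Phi$.
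\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
Let $\varphi:G\to\Gamma$ be a quasi-isometry. Conjugating the left
translations of $G$ by $\varphi$ gives quasi-isometries of $\Gamma$ with
common constants. By Theorem~\ref{main}, the one defined by $g\in G$ is
within a fixed distance of the left translation by a unique element
$\rho(g)$. By uniqueness, $\rho$ is a homomorphism. The map
$g\mapsto\rho(g)\varphi(1)$ is at bounded distance from $\varphi$. So
$\rho$ is a quasi-isometry, and hence it has finite kernel and its image
has finite index.
\end{proof}

\end{document}
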